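\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\HH}{H\!H}
\newcommand{\gr}{\mathsf{gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sz}{\mathrm{Sz}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\title{The Donald--Flanigan conjecture fails for almost all defect groups
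of class two and for the large Suzuki groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p$. The
Donald--Flanigan conjecture asserts that the group algebra over $k$ of any
finite group deforms to a separable algebra. We show that for every
prime $p$, including $p=2$, and for almost all $p$-groups $P$ of class two,
no block of any finite group with defect group $P$ has a semisimple
deformation. Indeed, every deformation of such a block has just one simple
module. We also show that the conjecture fails for infinitely many finite
simple groups, namely the Suzuki groups $\Sz(q)$ with $q\ge 2^{13}$ in
characteristic two. These examples come from blocks with a normal defect
group and cyclic inertial quotient.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

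This paper is concerned with whether a block of a finite group is a limit of
semisimple algebras in its own characteristic. We show that for almost all
defect groups of class two it never is, and that the same happens for an
infinite family of simple groups.

Throughout, $k$ is an algebraically closed field of characteristic $p$,
$K=k((t))$, and $\bar K$ is an algebraic closure of $K$. A
\emph{deformation} of a finite dimensional $k$-algebra $A$ is a
$k[[t]]$-algebra $\cA$, free of finite rank, with an isomorphism
$\cA/t\cA\cong A$. It is called semisimple, or separable, if the $K$-algebra
$K\otimes\cA$ is. In 1974, Donald and Flanigan~\cite{DF} conjectured that
$kG$ has a separable deformation for every finite group $G$. Donovan's
conjecture, of which a proof has been announced in~\cite{OAI}, says that
there are finitely many basic algebras of blocks with a given defect group.
The Donald--Flanigan conjecture says where these algebras lie in the variety
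of all algebras.

The conjecture is known for abelian groups~\cite{DF}, for groups with cyclic
or normal abelian Sylow $p$-subgroups~\cite{Sch,GS}, for blocks with
dihedral defect groups~\cite{ES}, for all but six finite reflection
groups~\cite{GGS}, and for generalised quaternion and certain other
metacyclic groups~\cite{Gi,GA}. The quaternion group of order eight was once
proposed as a counterexample, but Barnea and Ginosar~\cite{BG} found a
separable deformation for it. Gerstenhaber and Green~\cite{GG} deduced from
the conjecture that $\HH^1(kG)\ne0$ if $p$ divides $|G|$, and this
consequence was verified in~\cite{FJL}.

Benson, Kessar and Linckelmann~\cite{BKL} present blocks with normal abelian
defect group and abelian inertial quotient as quantised group algebras. Our
results show that, as regards deformations, blocks behave very differently
once the defect group has class two.

\begin{theorem}\label{th:all}
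Fix a prime $p$. Among the isomorphism classes of groups $P$ of order $p^n$
and class at most two, the proportion with the following property tends to
$1$ as $n\to\infty$.

If $B$ is any block of a finite group algebra over $k$ with defect group
$P$, and $\cA$ is any deformation of $B$, then $\bar K\otimes\cA$ has
exactly one simple module, and $K\otimes\cA$ is not semisimple.
\end{theorem}

We deduce this in Section~\ref{se:all} from the following criterion, which
is proved in Section~\ref{se:p}.

\begin{theorem}\label{th:p}
Let $P$ be a nontrivial finite $p$-group such that $W=[P,P]$ is central, and
$W$ and $P/W$ are elementary abelian. Suppose that
\begin{enumerate}
\item[\rm(i)] every element of $P\setminus W$ has at least $p^{27(p+1)}$
conjugates, and
\item[\rm(ii)] in every central extension of $P$, the inverse image of $W$
is central.
\end{enumerate}
Then there is an integer $h$ such that $x^{p^h}\in k[[t]]\cdot 1$ for every
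element $x$ of every deformation $\cA$ of $kP$. In particular,
$\bar K\otimes\cA$ is a local algebra, and $K\otimes\cA$ is not semisimple.
\end{theorem}

For an explicit example, let $q\ge p^{27(p+1)}$ be a power of $p$, and let
$P$ be the central product of two copies of a Sylow $p$-subgroup of
$\GL_3(q)$, with their centres identified. The noncentral classes have size
$q$. Each factor has commutator subgroup $W$, so (ii) follows from the three
subgroups lemma.

Our last theorem has the shortest proof, and we give it first, in
Section~\ref{se:Sz}.

\begin{theorem}\label{th:Sz}
Let $p=2$ and $q=2^{2n+1}\ge2^{13}$. Neither the group algebra of the simple
group $\Sz(q)$, nor that of the normaliser of one of its Sylow
$2$-subgroups, has a semisimple deformation.
\end{theorem}

The normaliser is a Frobenius group. Its group algebra is a block with a
normal defect group of class two and cyclic inertial quotient.

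A deformation of a group algebra is a product of deformations of its blocks,
and separability survives extension of scalars. So we obtain the following.

\begin{cor}
The Donald--Flanigan conjecture is false over every field of positive
characteristic $p$. For almost all $p$-groups $P$ of class two, it fails for
every finite group with Sylow $p$-subgroup $P$.
\end{cor}

\begin{remark}
Recent work, reported in~\cite[\S1.1]{Sun}, states that almost all finite
groups of order at most $N$ are $2$-groups of class two as $N\to\infty$.
Granting that statement, which is not used in our proofs,
Theorem~\ref{th:all} with $p=2$ shows that the conjecture fails for almost
all finite groups.
\end{remark}

We work with Gerstenhaber's obstruction theory~\cite{Ge}, and filter $kG$ by
the powers of the augmentation ideal of a normal subgroup $W$. A large
conjugacy class can only contribute deformations which lie deep in this
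filtration. Solving the deformation equation loses a bounded amount of
depth, but its quadratic term doubles the depth. The central classes need
separate treatment. For the Suzuki groups the inertial quotient removes
them, and for $p$-groups they only twist the group algebra by a cocycle. We
have not tried to optimise any constants.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Filtered cochains.}\label{se:filt}

Let $G$ be a finite group with a normal elementary abelian $p$-subgroup $W$.
Set
\[ A=kG,\qquad R=kW,\qquad \fn=J(R),\qquad I=\fn A. \]
Then $I$ is a nilpotent ideal with $I^j=\fn^jA$. For $j\le0$ we put
$\fn^j=R$ and $I^j=A$.

Write $\partial$ for the Hochschild coboundary, and for $2$-cochains $f,g$
put
\[ (f\circ g)(x,y,z)=f(g(x,y),z)-f(x,g(y,z)). \]
By \emph{coordinates} on a deformation $\cA$ of $A$ we mean a
$k[[t]]$-linear identification with $A[[t]]$ lifting the given one modulo
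$t$. The multiplication is then $\mu=\sum t^i\mu_i$, and associativity reads
\begin{equation}\label{eq:MC}
\partial\mu_j=\sum_{0<i<j}\mu_i\circ\mu_{j-i}.
\end{equation}
The change of coordinates $1+t^j\varphi$ fixes $\mu_i$ for $i<j$, and
replaces $\mu_j$ by $\mu_j-\partial\varphi$.

\begin{defn}
An $i$-cochain $f$ on $A$ with values in $A$ has \emph{level $d$} if
\[ f(I^{a_1},\dots,I^{a_i})\subseteq I^{a_1+\dots+a_i+d}
\qquad\text{for all }a_1,\dots,a_i\ge0. \]
\end{defn}

A cochain of level $d$ has values in $I^d$, and also has every smaller
level. If $f$ and $g$ have levels $d$ and $d'$, both nonnegative, then
$f\circ g$ has level $d+d'$.

\begin{lemma}\label{le:level}
Let $d\ge0$, and let $f$ be a $2$-cochain with values in $I^{d+p}$ such that
$\partial f$ has level $d$. Then there is a linear map
$\varphi\colon A\to I^{d+p}$ such that $f-\partial\varphi$ has level $d$.
\end{lemma}

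\begin{proof}
Since $I$ is nilpotent, $f$ has level $e$ for some integer $e$. It is enough
to show that if $e<d$ then we can raise the level to $e+1$.

The algebra $\gr A=\bigoplus I^j/I^{j+1}$ is the skew group algebra of $G/W$
over the truncated polynomial algebra $\gr R$. So it has a presentation with
generators in degrees $0$ and $1$ and relations in degrees at most $p$. Now
$f$ induces a $2$-cochain $\bar f$ on $\gr A$, homogeneous of degree $e$.
This is a cocycle because $\partial f$ has level $e+1$. It vanishes on pairs
of total degree less than $D=d+p-e$, and $D>p$.

Let $\gr A\oplus(\gr A)\epsilon$ be the graded square zero extension defined
by $\bar f$, with $\epsilon$ in degree $-e$. Products of total degree less
than $D$ in the first summand are the same as in $\gr A$. Hence the
generators of $\gr A$, placed in the first summand, satisfy the defining
relations. They determine a graded algebra homomorphism
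$x\mapsto x-\bar\varphi(x)\epsilon$, where $\bar\varphi$ is zero in degrees
less than $D$. Thus $\bar f=\partial\bar\varphi$, and $\bar\varphi$ is
homogeneous of degree $e$ with values in degrees at least $d+p$. Lift
$\bar\varphi$ to a map $\varphi\colon A\to I^{d+p}$ of level $e$. Then
$f-\partial\varphi$ has level $e+1$ and still satisfies the hypotheses.
\end{proof}

For integers $a\le b$, set $R[a,b]=\fn^a/\fn^b$. The inclusions between
powers of $\fn$ induce the \emph{shift map}
\[ R[a,b]\to R[a-p+1,\,b-p+1]. \]

\begin{lemma}\label{le:shift}
Let $W_1\le W$ have rank $\ell$, and let it act on $R$ by multiplication. If
$b\le(p-1)\ell$ and $i\le2$, then the shift map induces zero on
$H^i(W_1,-)$.
\end{lemma}

\begin{proof}
Extend a basis of $W_1$ to a basis $z_1,z_2,\dots$ of $W$, and grade $R$ by
giving each $z_j-1$ degree one. Then $R$ is a graded free $kW_1$-module. So
$H^i(W_1,R)=0$ for $i>0$, and $H^0(W_1,R)$ lies in degrees at least
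$(p-1)\ell$.

Let $F_*$ be the minimal graded free resolution of $k$ over $kW_1$. The
degrees of the generators of $F_0,F_1,F_2,F_3$ lie in $\{0\}$, $\{1\}$,
$\{2,p\}$, $\{3,p+1\}$ respectively. Thus for $i\le 2$, the degree of a
generator of $F_{i+1}$ exceeds that of a generator of $F_i$ by at most
$p-1$.

Let $f\colon F_i\to R[a,b]$ be a nonzero cocycle, which we may take to be
homogeneous of some degree $e$. If $F_{i+1}$ has a generator of degree at
least $b-e$, then the values of $f$ have degree at least $b-p+1$, and the
shift map kills $f$. Otherwise, the homogeneous lift of $f$ to $R$ is a
cocycle. This is impossible if $i=0$. If $i>0$, the lift is the coboundary
of a map $g\colon F_{i-1}\to R$ of degree $e$. As $f\ne0$, some generator of
$F_i$ has degree at least $a-e$. So $g$ has values in $\fn^{a-p+1}$, and the
image of $f$ is a coboundary.
\end{proof}

We shall combine this lemma with the following standard observation.

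\begin{remark}\label{rk:ghost}
A composite of $j$ maps between filtered vector spaces, each filtration
having $j$ factors, is zero if each map induces zero on all the factors. For
example, consider a natural first quadrant spectral sequence, and a sequence
of maps each inducing zero on $E_2^{ij}$ for $i+j\le2$. Then the composite
of three of them induces zero on the abutment in degrees at most two.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{th:Sz}.}\label{se:Sz}

In this section $p=2$, $m=2n+1\ge13$, $q=2^m$ and $\theta=2^{n+1}$. We use
the following facts from Suzuki~\cite{Su}. A Sylow $2$-subgroup $U$ of
$\Sz(q)$ meets each of its other conjugates trivially, and its normaliser is
$G=U\rtimes E$ with $E=\bF_q^\times$. Here $U=\bF_q\times\bF_q$, with
\[ (a,b)(a',b')=(a+a',\,b+b'+a^\theta a'), \]
and $\lambda\in E$ sends $(a,b)$ to $(\lambda a,\lambda^{1+\theta}b)$. We
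apply Section~\ref{se:filt} to $G$ and $W=\{(0,b)\}=Z(U)$, and we put
$V=U/W$.

We have $(1+\theta)(\theta-1)\equiv1\pmod{q-1}$. So the character
$\kappa\colon\lambda\mapsto\lambda^{1+\theta}$ of $E$ is faithful, and
$\lambda=\kappa(\lambda)^{\theta-1}$. For $0\le j<q-1$, define the
\emph{length} of $\kappa^j$ to be the number of ones in the binary expansion
of $j$. It is unchanged by squaring the character.

\begin{lemma}\label{le:weights}
We have $(H^2(U,k)\otimes R/\fn^7)^E=0$.
\end{lemma}

\begin{proof}
The characters of $E$ on $\fn/\fn^2$ are the $\kappa^{2^i}$, each occurring
once, and $\gr R$ is the exterior algebra on this space. So the characters
on $R/\fn^7$ have length at most $6$. We show that those on the dual of
$H^2(U,k)$ have length at least $n+1\ge7$.

Write $H^*(V,k)=k[x_i]$ and $H^*(W,k)=k[y_i]$ with $i\in\bZ/m$, where
$x_i(a)=a^{2^i}$ and $y_i(b)=b^{2^i}$. Put $h=n+1$, so that $2h=1$ in
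$\bZ/m$. In the spectral sequence of the central extension we have
$d_2y_i=x_ix_{i+h}$.

The term $E_3^{20}$ has a basis consisting of the remaining quadratic
monomials. Up to a shift of indices these are the $x_0x_j$ with
$0\le j\le n-1$. The dual character is $\kappa$ to the power
$(\theta-1)(1+2^j)$. This exponent is $2(\theta-1)$ if $j=0$, and is
$2^{n+1+j}+(\theta-1-2^j)$ otherwise. In both cases the length is $n+1$.

The pairs $\{i,i+h\}$ are the edges of an $m$-cycle. So $E_3^{11}$ has as a
basis the elements $x_{i+2h}y_i+x_iy_{i+h}$. For $i=0$ the dual character is
$\lambda\mapsto\lambda^{3+\theta}$. This is $\kappa^{2\theta-1}$, which has
length $n+2$.

Finally, $E_3^{02}$ is spanned by the $y_i^2$. The $k$-linear extension of
the Bockstein sends $x_i$ to $x_{i-1}^2$ and $y_i$ to $y_{i-1}^2$, and it
commutes with transgression. Hence
\[ d_3(y_{i-1}^2)=x_{i-1}^2x_{i+h}+x_ix_{i+h-1}^2 \]
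modulo the ideal generated by the $x_jx_{j+h}$. The second monomial lies in
this ideal, since $h-1=-h$ in $\bZ/m$. The first does not, since
$h+1\ne\pm h$. So $d_3$ is injective and $E_\infty^{02}=0$.
\end{proof}

\begin{prop}\label{pr:Sz}
The map $\HH^2(A,A/I^{10})\to\HH^2(A,A/I^7)$ is zero.
\end{prop}

\begin{proof}
We have $\HH^2(A,A/I^j)=H^2(U,A/I^j)^E$, for the conjugation action. Choose
coset representatives $g_v$ for $W$ in $U$, with $g_0=1$. As a $U$-module,
$A/I^j$ is the direct sum of the modules
\[ R/\fn^j,\qquad (R/\fn^j)g_v\quad(0\ne v\in V),\qquad
(kU/\fn^jkU)e\quad(1\ne e\in E). \]
The first of these, and the sum of the others, are stable under $E$. For
$j=7$ the first contributes nothing, by Lemma~\ref{le:weights}. For the
others we use the spectral sequence $H^*(V,H^*(W,-))$. The map in question
is a composite of three shift maps, so by Remark~\ref{rk:ghost} it suffices
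to show that each of them is zero on the $E_2$ page in total degree at most
two.

On $(R/\fn^j)g_v$ the group $W$ acts trivially, and $u\in V$ acts as
multiplication by the commutator $u^\theta v+uv^\theta\in W$. The kernel of
this homomorphism $V\to W$ is $V_2=\{0,v\}$. So $V=V_1\times V_2$, where
$V_1$ maps isomorphically to a subgroup of $W$ of rank $m-1\ge10$. The
K\"unneth formula and Lemma~\ref{le:shift} give the required vanishing.

On $(kU/\fn^jkU)e$, an element $w\in W$ acts as multiplication by
$wew^{-1}e^{-1}$. Since $e$ has no nontrivial fixed points on $W$, this
defines an automorphism of $W$. So Lemma~\ref{le:shift} shows that the shift
maps are already zero on $H^i(W,-)$ for $i\le2$.
\end{proof}

\begin{lemma}\label{le:TI}
Let $H$ be a subgroup of a finite group $L$ such that $H\cap H^g$ has order
prime to $p$ for all $g\in L\setminus H$. If $kL$ has a semisimple
deformation, then so does $kH$.
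\end{lemma}

\begin{proof}
We have $kL=kH\oplus X$ as $kH$-bimodules, where $X$ is spanned by
$L\setminus H$. By hypothesis $X$ is a projective bimodule, hence also
injective, and so $\HH^2(kH,X)=0$.

Let $\cA$ be a deformation of $kL$. If $\mu_i(kH,kH)\subseteq kH$ for $i<j$,
then by~\eqref{eq:MC} the $X$-component of the restriction of $\mu_j$ to
$kH$ is a cocycle. A change of coordinates $1+t^j\varphi$ removes it. In the
limit, $\cA'=kH[[t]]$ is a subalgebra of $\cA$ and a deformation of $kH$.
Its identity element is an idempotent congruent to $1$ modulo $t$, so it is
the identity of $\cA$.

The $\cA'$-bimodule $\cA/\cA'$ is free over $k[[t]]$ and projective modulo
$t$, so it is projective. Thus $\cA$ is projective as a left $\cA'$-module,
and has $\cA'$ as a bimodule summand. Every $K\otimes\cA'$-module is
therefore a summand of the restriction of a $K\otimes\cA$-module. If
$K\otimes\cA$ is semisimple, then such a restriction is projective.
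\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Sz}]
Let $\cA$ be a deformation of $A=kG$. Suppose that $\mu_i$ has level $5$ for
$0<i<j$. By~\eqref{eq:MC}, $\partial\mu_j$ has level $10$, so $\mu_j$ is a
cocycle modulo $I^{10}$. By Proposition~\ref{pr:Sz} we may subtract a
coboundary so that $\mu_j$ has values in $I^7$. By Lemma~\ref{le:level} we
may subtract another so that it has level $5$.

These changes of coordinates converge. So we may assume that $\mu_i$ has
level $5$ for all $i>0$. Then $I[[t]]$ is a nonzero nilpotent ideal of
$\cA$, and $K\otimes\cA$ is not semisimple. The statement for $\Sz(q)$
follows from Lemma~\ref{le:TI}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{th:p}.}\label{se:p}

Let $P$ and $W$ be as in the theorem, and apply Section~\ref{se:filt} with
$G=P$. Put $V=P/W$, and let $\omega\colon\Lambda^2V\to W$ be the commutator
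map. Choose coset representatives $g_v$ with $g_0=1$, so that
$A=\bigoplus_v Rg_v$ is graded by $V$.

Fix a complement $D$ to the kernel of $\omega$ in $\Lambda^2V$. Let $M$ be
an abelian group with trivial action. We say that a $2$-cocycle
$\gamma\colon V\times V\to M$ is \emph{reduced} if it is normalised and the
homomorphism $u\wedge v\mapsto\gamma(u,v)\gamma(v,u)^{-1}$ is trivial on
$D$.

\begin{lemma}\label{le:red}
Inflation is an isomorphism from the group of classes of reduced cocycles in
$H^2(V,M)$ onto $H^2(P,M)$.
\end{lemma}

\begin{proof}
Write $P=F/N$ with $F$ free, and $W=T/N$. By Hopf's formula, the kernel of
$H_2(P,\bZ)\to H_2(V,\bZ)=\Lambda^2V$ is $[F,T]/[F,N]$. This is trivial by
hypothesis~(ii), applied to $F/[F,N]$. The image is the kernel of $\omega$.
Since $H_1(P,\bZ)=V$, the lemma follows by comparing the universal
coefficient sequences of $V$ and $P$.
\end{proof}

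Set $k_n=k[t]/(t^n)$ and $S_n=k_n\otimes R$, with augmentation
$\varepsilon\colon S_n\to k_n$. For a function
$\gamma\colon V\times V\to1+tS_n$, let $\mu_\gamma$ be the $S_n$-bilinear
product on $k_n\otimes A$ given by
\[ \mu_\gamma(g_u,g_v)=\gamma(u,v)g_ug_v. \]
The coefficients of the powers of $t$ in $\mu_\gamma$ have level $0$. If
$\gamma$ is a normalised cocycle, we get an associative $V$-graded algebra
$B(\gamma)$ with $S_n$ in its centre. In it we have
$g_ug_v=\chi(u,v)g_vg_u$, where $\chi\colon V\times V\to S_n^\times$ is
bimultiplicative and reduces to $\omega$ modulo $t$. In particular,
\begin{equation}\label{eq:chi}
\chi(u,v)^p=1.
\end{equation}
We continue to write $I^j$ for $k_n\otimes I^j$.

Let $X$ be an $S_n$-module, and let $B=B(\gamma)$. A cochain on $B$ with
values in $B\otimes_{S_n}X$ has \emph{degree} $v\in V$ if it sends elements
of degrees $u_1,\dots,u_i$ to an element of degree $u_1+\dots+u_i+v$. The
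Hochschild complex of $B$ over $k_n$ is the direct sum of its parts of
degree $v$. From now on we put
\[ c=9(p^2-1). \]

\begin{prop}\label{pr:van}
Let $n\ge1$ and $S=S_{n+1}$. Let $B=B(\gamma)$ for a normalised cocycle
$\gamma$ with values in $1+tS$, and set $\fa_j=t^nS+t\fn^jS$. For $v\ne0$,
the natural map
\[ \fa_{2c}/t\fn^{3c}S\to\fa_c/t\fn^{2c}S \]
induces zero on the degree $v$ part of $\HH^2(B,B\otimes_S-)$.
\end{prop}

\begin{proof}
The enveloping algebra $B^e$ over $k_{n+1}$ is free over its diagonal
subalgebra $\Delta=\bigoplus_uB_u\otimes B_u^{\mathrm{op}}$, and
$B\cong B^e\otimes_\Delta S$. So the degree $v$ part of
$\HH^*(B,B\otimes_SX)$ is $\Ext^*_\Delta(S,g_v\otimes X)$. Now $\Delta$ is a
crossed product of $S^e$ by $V$, and conjugation by $W$ is trivial. The
Hochschild--Serre spectral sequence for these $\Ext$ groups therefore has
\begin{equation}\label{eq:ss}
E_2^{ij}=H^i(V,X)\otimes H^j(W,k),
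\end{equation}
where $u\in V$ acts on $X$ as multiplication by $\chi(u,v)$.

The map in the statement is the composite of $9(p+1)$ maps
$X_j\to X_{j+1}$, where
\[ X_j=\fa_{2c-j(p-1)}/t\fn^{3c-j(p-1)}S. \]
Let $\fq$ be the ideal of $k_{n+1}$ generated by the elements
$\varepsilon(\chi(u,v))-1$ for $u\in V$. It is generated by one of them, so
$\fq^p=0$ by~\eqref{eq:chi}. The ideals $(t^n)+t\fq^i$, for $0\le i\le p$,
followed by $0$, induce a filtration of each $X_j$ with $p+1$ factors. Each
factor has the form $Y\otimes_kR[a,b]$ with $b\le3c$, where $Y$ is a
$k_{n+1}/\fq$-module not depending on $j$. For the last factor, $Y=(t^n)$
and $a\le0$. On each factor, $X_j\to X_{j+1}$ induces the shift map.

By hypothesis~(i), there is a subgroup $V_1\le V$ which $\omega(-,v)$ maps
isomorphically onto a subgroup $W_1\le W$ of rank $\ell=27(p+1)$. Note that
$3c=(p-1)\ell$. Let $u_1,\dots,u_\ell$ be a basis of $V_1$, and extend the
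elements $z_i=\omega(u_i,v)$ to a basis of $W$. By~\eqref{eq:chi}, there is
a $k_{n+1}$-algebra endomorphism of $S/\fq S$ which sends $z_i$ to
$\chi(u_i,v)$ for $i\le\ell$ and fixes the other basis elements. It is the
identity modulo $t$, so it is an automorphism. By the definition of $\fq$,
it preserves the augmentation ideal and hence its powers.

This automorphism identifies the action of $V_1$ on $Y\otimes R[a,b]$ with
the action of $W_1$ by multiplication, compatibly with the shift maps. By
Lemma~\ref{le:shift}, the shift maps on the factors induce zero on
$H^i(V_1,-)$ for $i\le2$.

We now apply Remark~\ref{rk:ghost} three times. By the spectral sequence for
$V_1\le V$, a composite of three shift maps is zero on $H^i(V,-)$ for
$i\le2$. By~\eqref{eq:ss}, a composite of nine is zero on the degree $v$
part of $\HH^2$. Finally, the filtration of $X_j$ induces one on $\HH^2$
whose $p+1$ factors are subquotients of the cohomology of the factors of
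$X_j$. So the composite of all $9(p+1)$ maps is zero.
\end{proof}

\begin{prop}\label{pr:ind}
Let $\cA$ be a deformation of $kP$, and let $n\ge1$. There are coordinates
on $\cA$ and a reduced cocycle $\gamma\colon V\times V\to1+tS_n$ such that
\[ \mu\equiv\mu_\gamma+\sum_{0<i<n}t^i\nu_i\pmod{t^n}, \]
where each $\nu_i$ has values in $I^{2c}$ and has level $2c-p$.
\end{prop}

\begin{proof}
There is nothing to prove for $n=1$. Assume the statement for $n$. We work
modulo $t^{n+1}$, and put $S=S_{n+1}$.

\smallskip
\emph{Step 1: the cocycle $\gamma$ lifts.} The group $1+tS_n$ is the direct
product of $1+tk_n$ and $1+t\fn S_n$. Write $\gamma=\gamma_0\gamma_1$
accordingly. The group $1+t\fn S$ has exponent $p$, so its map onto
$1+t\fn S_n$ splits. Thus $\gamma_1$ lifts to a reduced cocycle
$\gamma_1'$.

Lift $\gamma_0$ to a cochain $\gamma_0'$ with values in $1+tk_{n+1}$. Its
coboundary is $1+t^n\vartheta$ for a $3$-cocycle $\vartheta$ on $V$ with
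values in $k$. We have $\mu\equiv\mu_{\gamma_0'\gamma_1'}+t^nf\pmod I$ for
some $2$-cochain $f$ on $A$. So associativity of $\mu$ gives
\[ \vartheta(\bar g,\bar h,\bar l)\,ghl\equiv\pm\,\partial f(g,h,l)\pmod I
\qquad(g,h,l\in P). \]
Applying the augmentation of $kP$ shows that the inflation of $\vartheta$ to
$P$ is a coboundary. This means that the inflated class of $\gamma_0$ lifts
to $H^2(P,1+tk_{n+1})$. By Lemma~\ref{le:red}, the class of $\gamma_0$ lifts
to the class of a reduced cocycle. Since coboundaries lift, so does
$\gamma_0$ itself.

Thus $\gamma$ lifts to a reduced cocycle $\gamma'$ with values in $1+tS$.
Let $B=B(\gamma')$, with Hochschild coboundary $\partial_B$, and put
$\nu=\mu-\mu_{\gamma'}=\sum_{i=1}^nt^i\nu_i$.

\smallskip
\emph{Step 2: the class of $\nu$.} The cochain $\nu$ has values in
$\fa_{2c}B$. Associativity gives $\partial_B\nu=\nu\circ\nu$, and the right
hand side involves only the $\nu_i$ with $i<n$. So it has values in
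$tI^{4c-p}\subseteq tI^{3c}$. By Proposition~\ref{pr:van}, each component of
$\nu$ of degree $v\ne0$ is congruent modulo $tI^{2c}$ to the coboundary of a
map $B\to\fa_cB$.

The component of degree $0$ is congruent modulo $tI^{2c}$ to $t^nf$, where
$f$ is a cocycle of degree $0$ on $A$ with values in $A/I^{2c}$. Writing
$f(g,h)=\xi(g,h)gh$ identifies the complex of such cochains with the complex
of group cochains on $P$ with values in the trivial module $R/\fn^{2c}$. By
Lemma~\ref{le:red}, $\xi$ is cohomologous to the inflation of a reduced
cocycle. Using a linear splitting, lift the latter to a reduced cocycle
$\xi'$ with values in $R$. Then $\gamma''=\gamma'(1+t^n\xi')$ is reduced,
and there is a $k_{n+1}$-linear map $\varphi\colon B\to\fa_cB$ with
\begin{equation}\label{eq:nu}
\nu\equiv\partial_B\varphi+(\mu_{\gamma''}-\mu_{\gamma'})\pmod{tI^{2c}}.
\end{equation}

\smallskip
\emph{Step 3: changing coordinates.} We claim that $1+\varphi$ induces an
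algebra homomorphism $\cA/t^{n+1}\cA\to B(\gamma'')/I^{2c}$. The map
$\varphi$ has values in $tB$, and $\mu_{\gamma''}-\mu_{\gamma'}$ has values
in $t^nB$. So by~\eqref{eq:nu}, the failure of multiplicativity at $(x,y)$
is
\[ \varphi(\nu(x,y))-\varphi(x)\varphi(y)\pmod{I^{2c}}. \]
The second term lies in $\fa_c^2B\subseteq I^{2c}$.

For the first term, we have $\nu(x,y)\in t^nB+tI^{2c}$ and
$\varphi(t^nB)=0$. Multiplying~\eqref{eq:nu} by $t$ shows that $t\varphi$
induces a derivation $B\to I^c/I^{2c}$. Such a derivation kills $I^{c+1}$,
by the Leibniz rule. So $\varphi(tI^{2c})\subseteq I^{2c}$, and the claim
follows.

After changing coordinates by $1+\varphi$, we therefore have
$\mu=\mu_{\gamma''}+\sum_{i=1}^nt^i\nu_i$ for new cochains $\nu_i$, all with
values in $I^{2c}$. It remains to arrange their levels. Suppose that $\nu_i$
has level $2c-p$ for $i<j$. By associativity of $\mu$ and $\mu_{\gamma''}$,
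the cochain $\partial\nu_j$ is a sum of composites of these $\nu_i$ with
each other and with coefficients of $\mu_{\gamma''}$. So it has level
$2c-p$. By Lemma~\ref{le:level}, a change of coordinates $1+t^j\psi$, with
$\psi$ taking values in $I^{2c}$, gives $\nu_j$ level $2c-p$. This does not
alter the multiplication modulo $I^{2c}$, nor the $\nu_i$ with $i<j$. Doing
this for $j=1,\dots,n$ completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:p}]
Choose $h$ such that $I^{p^{h-1}}=0$ in $kP$. Given $j\ge1$, apply
Proposition~\ref{pr:ind} with $n=pj$. Modulo $t^n$, all coefficients of
$\mu$ have level $0$. So $I$ is an ideal of $\cA/t^n\cA$ whose $p^{h-1}$st
power is zero. The quotient is a twisted group algebra of $V$ over $k_n$,
with commutators $\varepsilon(\chi(u,v))$.

By~\eqref{eq:chi} we have $(\varepsilon(\chi(u,v))-1)^p=0$ in $k_{pj}$, so
these commutators are $1$ modulo $t^j$. Thus the quotient of $\cA/t^j\cA$ by
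$I$ is commutative, and is spanned by elements whose $p$th powers are
scalars. Hence for $x\in\cA/t^j\cA$, the element $x^p$ is a scalar plus an
element of $I$, and $x^{p^h}$ is a scalar. As $j$ is arbitrary,
$x^{p^h}\in k[[t]]\cdot1$ for all $x\in\cA$.

This is a polynomial condition on $x$, and $\cA$ is Zariski dense in
$\bar K\otimes\cA$. So every element of $\bar K\otimes\cA$ has scalar
$p^h$th power. There are therefore no idempotents other than $0$ and $1$,
and the algebra is local. If $K\otimes\cA$ were semisimple, it would be a
division algebra of degree one over its centre, hence commutative. But
$\cA/t\cA=kP$ is not commutative.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{th:all}.}\label{se:all}

Our counting follows Higman~\cite{Hi}. Results saying that a typical
$p$-group has only $p$-automorphisms and forces nilpotent fusion are due to
Helleloid and Martin~\cite{HM} and Henn and Priddy~\cite{HP}. They count
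groups differently, so we prove the estimates that we need.

In the next three lemmas, $V$ and $W$ are $\bF_p$-spaces of dimensions $r$
and $m$ with $m\le r\le4m$. Limits are taken as $r\to\infty$, uniformly in
$m$.

\begin{lemma}\label{le:prob}
The proportion of $\omega\in\Hom(\Lambda^2V,W)$ with the following
properties tends to~$1$.
\begin{enumerate}
\item[\rm(a)] For $v\ne0$, the map $\omega(-,v)$ has rank at least
$27(p+1)$.
\item[\rm(b)] The elements
$u\otimes\omega(v,w)+v\otimes\omega(w,u)+w\otimes\omega(u,v)$ span
$V\otimes W$.
\item[\rm(c)] If $V'\le V$ and $\dim V'\ge r/3$, then $\omega(\Lambda^2V')$
has codimension less than $20$ in $W$.
\item[\rm(d)] For $0\ne\zeta\in W^*$, the radical of the form $\zeta\omega$
has dimension less than $r/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
We bound the probability that each property fails for a random $\omega$.

(a) For fixed $v$, the map $V/\langle v\rangle\to W$ is uniformly
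distributed. So the probability is at most $p^{\,r+27(p+1)(r+m)-(r-1)m}$.

(b) By duality, failure means that
$\sum_{i=1}^j\lambda_i\wedge\zeta_i\omega=0$ for some $j\ge1$, some
independent $\lambda_i\in V^*$ and some independent $\zeta_i\in W^*$. There
are at most $p^{j(r+m)}$ choices of these. For each of them, the sum is
uniformly distributed in a space of dimension
$\binom r3-\binom{r-j}3\ge\frac jr\binom r3$. The sum over $j$ of the
resulting bounds tends to $0$.

(c) The probability is at most
$p^{\,r^2+20m-20\binom{\lceil r/3\rceil}2}$.

(d) Put $\rho=\lceil r/4\rceil$. There are at most $4p^{\rho(r-\rho)}$
subspaces of dimension $\rho$. Each lies in the radical of a given
$\zeta\omega$ with probability $p^{-\rho(r-\rho)-\binom\rho2}$. So the
probability is at most $4p^{\,m-\binom\rho2}$.
\end{proof}

\begin{lemma}\label{le:fix}
For $(g,h)\in\GL(V)\times\GL(W)$, let $f(g,h)$ be the codimension of its
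fixed space on $\Hom(\Lambda^2V,W)$. The sum of $p^{-f(g,h)}$, over the
pairs in which $g$ and $h$ are not both scalar, tends to $0$.
\end{lemma}

\begin{proof}
Extend scalars to $k$. For an operator $g$, let $\sigma(g)$ be the least
rank of $g-\lambda$ for $\lambda\in k$. The number of $g\in\GL_r(p)$ with
$\sigma(g)=\sigma$ is at most $p^{2r\sigma+1}$, because $\lambda\in\bF_p$
when $\sigma<r/2$. A space $M$ on which $g$ acts is generated over $k[g]$ by
$\dim M-\sigma(g)$ elements. Applying this to $\Lambda^2V$ and to $W^*$
gives
\[ f(g,h)\ge\max\bigl\{m\,\sigma(\Lambda^2g),\ \tbinom r2\sigma(h)\bigr\}. \]
So it suffices to show that $\sigma(\Lambda^2g)\ge r\sigma(g)/10$ for
$r\ge20$.

Put $j=\min\{\lceil\sigma(g)/2\rceil,\lfloor r/4\rfloor\}$, so that
$j\ge\sigma(g)/5$. If $L$ is a subspace of codimension at least two and
$gv\in kv+L$ for all $v\notin L$, then some $g-\lambda$ has image in $L$. We
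can therefore choose $v_1,\dots,v_j$ successively so that the $2j$ vectors
$v_i$, $gv_i$ are independent. Let $L$ be their span, and let $C$ be a
complement to $g^{-1}L$. For $w_i\in C$, the image of
$(\Lambda^2g-\lambda)\sum v_i\wedge w_i$ in
$(L\wedge V)/\Lambda^2L\cong L\otimes V/L$ is
\[ \sum gv_i\otimes\overline{gw_i}-\lambda\sum v_i\otimes\overline{w_i}. \]
This vanishes only if all the $w_i$ are zero. So $\Lambda^2g-\lambda$ has
rank at least $j(r-2j)\ge jr/2$.
\end{proof}

The group $\Gamma=\GL(V)\times\GL(W)$ acts on $H^2(V,W)$, and taking
commutators gives an equivariant surjection
$H^2(V,W)\to\Hom(\Lambda^2V,W)$. Call a class in $H^2(V,W)$, and the group
$P$ which it defines, \emph{good} if its stabiliser in $\Gamma$ is trivial
and its commutator map satisfies (a)--(d).

\begin{lemma}\label{le:good}
If $P$ is good and $r\ge160$, then $P$ has the property stated in
Theorem~\ref{th:all}.
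\end{lemma}

\begin{proof}
By (b), $\omega$ is surjective, so $W=[P,P]=\Phi(P)$. Condition (a) is
hypothesis~(i) of Theorem~\ref{th:p}. In any central extension of $P$,
commutators between lifts of elements of $P$ and lifts of elements of $W$
define a homomorphism on $V\otimes W$. By the Hall--Witt identity it kills
the elements in (b), so it is trivial. Thus hypothesis~(ii) holds as well.

Let $B$ be a block with defect group $P$. We show that $B$ is nilpotent.
Since the stabiliser in $\Gamma$ is trivial, $\Aut(P)$ acts trivially on
$P/\Phi(P)$ and is a $p$-group. By Alperin's fusion theorem, it remains to
show that the fusion system of $B$ has no essential subgroup $Q$.

Such a subgroup contains $W$, so it is normal in $P$. Write $|Q:W|=p^a$ and
$|W:\Phi(Q)|=p^e$. The nontrivial group $P/Q$ acts faithfully on
$Q/\Phi(Q)$, so $e\ge1$. By \cite[Proposition~6.11]{Sa}, an essential
subgroup satisfies $|N_P(Q):Q|^2\le|Q:\Phi(Q)|$. (This is our only use of a
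result depending on the classification of finite simple groups.) Thus
$2(r-a)\le a+e$. Since $e\le m\le r$, we get $a\ge r/3$. Then (c) gives
$e<20$, and so $2a-r>(r-40)/3\ge r/4$. Choose $0\ne\zeta\in W^*$ vanishing
on $\Phi(Q)$. Then $Q/W$ is totally isotropic for $\zeta\omega$, so the
radical of this form has dimension at least $2a-r$. This contradicts (d).

By Puig's theorem~\cite{Pu}, the nilpotent block $B$ is a matrix algebra
over $kP$. Matrix units lift, so every deformation of $B$ is a matrix
algebra over a deformation of $kP$. Now apply Theorem~\ref{th:p}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:all}]
We show that almost all groups $P$ of order $p^n$ and class at most two are
good. Put $V=P/[P,P]$ and $W=[P,P]$. Let $r_j$ and $m_j$ be the ranks of the
abelian groups $p^{j-1}V$ and $p^{j-1}W$, and set $r=r_1$, $m=m_1$ and
$u=n-r-m$. Given $V$ and $W$, the group $P$ is determined by an element of
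$H=H^2(V,W)$. By the universal coefficient theorem,
\begin{equation}\label{eq:H}
\log_p|H|=\sum_jm_j\binom{r_j+1}2.
\end{equation}
For given $r$ and $u$ there are at most $4^u$ pairs $(V,W)$.

Suppose first that $u=0$ and $n/4\le m\le n/2$. A pair of scalars other than
$(1,1)$ acts as a nontrivial scalar on either the subspace $\Ext(V,W)$ or
the quotient $\Hom(\Lambda^2V,W)$ of $H$. So its fixed space has codimension
at least $rm$. Together with Lemma~\ref{le:fix}, this shows that the fixed
spaces of the nonidentity elements of $\Gamma$ have total size $o(|H|)$. By
Lemma~\ref{le:prob} and Burnside's lemma, there are
$(1-o(1))|H|/|\Gamma|$ good orbits and $o(|H|/|\Gamma|)$ others. Distinct
good orbits give nonisomorphic groups. So almost all groups with these
invariants are good. Taking $m=\lfloor n/3\rfloor$, we see that there are at
least $p^{2n^3/27-O(n^2)}$ good groups of order $p^n$.

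Next we discard the groups far from this range. We have
$m_jr_j^2/2\le\frac2{27}(r_j+m_j)^3$, and the numbers $r_j+m_j$ are
nonincreasing with sum $n$. If $u>n/100$, then~\eqref{eq:H} is therefore at
most $\frac2{27}(0.99)^2n^3+O(n^2)$. If $u\le n/100$ and $m$ lies outside
the interval $[n/4,9n/20]$, then it is at most
$(\frac9{128}+10^{-6})n^3+O(n^2)$. Both coefficients are less than $2/27$,
so these groups are negligible.

There remains the case $1\le u\le n/100$ and $n/4\le m\le9n/20$. Choose
elementary abelian direct summands $V_0$ of $V$ and $W_0$ of $W$, of ranks
$r-r_2$ and $m-m_2$, together with complements. The group
$\Gamma_0=\GL(V_0)\times\GL(W_0)$ acts on $H$, and $H$ maps equivariantly
onto $\Hom(\Lambda^2V_0,W_0)$. By Lemma~\ref{le:fix} and Burnside's lemma,
the number of orbits is at most $(p^2+1)|H|/|\Gamma_0|$ for large $n$. Its
logarithm to base $p$ is at most
\[ m\binom{r+1}2-r^2-m^2+u^3+2un+O(1). \]
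On the other hand, the number of good groups with ranks $r$ and $m+u$ has
logarithm at least
\[ (m+u)\binom{r+1}2-r^2-(m+u)^2-O(1). \]
Since $r\ge n/2$, the second expression exceeds the first by at least
$un^2/10$ for large $n$. So the ratio of the number of remaining groups to
the number of good groups is at most $n\sum_{u\ge1}4^up^{-un^2/10}$, which
tends to $0$. Lemma~\ref{le:good} completes the proof.
\end{proof}

\end{document}
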